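\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\K}{\mathrm{K}}
\newcommand*{\Ktop}{\mathrm{K}^{\mathrm{top}}}
\newcommand*{\CI}{\mathcal{CI}}
\newcommand*{\Dirac}{\mathsf{D}}
\newcommand*{\ADir}{\mathsf{P}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Comp}{\mathbb{K}}
\newcommand*{\Mag}{\mathbb{M}}
\newcommand*{\Units}{\mathcal{U}}
\newcommand*{\Paths}{\mathcal{P}}
\newcommand*{\Gt}{\widetilde{G}}
\newcommand*{\Ft}{\widetilde{F}}
\newcommand*{\gen}[1]{\langle#1\rangle}
\newcommand*{\rcross}{\mathbin{\ltimes_{\mathrm{r}}}}
\newcommand*{\cross}{\mathbin{\ltimes}}
\newcommand*{\defeq}{\mathrel{:=}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
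\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The assembly map via a-T-menable covers]{The Baum-Connes Assembly
  Map via\\ a-T-menable Covers of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that every countable group is the quotient of a group with the
  Haagerup property by a locally finite normal subgroup.  A functorial variant
  of this cover has a torsion-free, locally nilpotent, acyclic kernel, and its
  quotient map yields a Dirac morphism in the sense of Meyer and Nest.  Thus
  the Baum-Connes assembly map of any countable group, with any coefficients,
  is the map on the K-theory of reduced crossed products induced by a single
  epimorphism of groups.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a countable group and let $A$ be a separable $C^*$-algebra on which
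$G$ acts.  The Baum-Connes assembly map
\begin{equation}  \label{eq:assembly}
  \mu_A\colon \Ktop_*(G,A)\to\K_*(G\rcross A)
\end{equation}
compares a group that is built from the proper actions of $G$ with the
$\K$-theory of the reduced crossed product.  Nigel Higson and Gennadi Kasparov
proved that it is bijective if $G$ is \emph{a-T-menable}, that is, has the
Haagerup property (\cite{HK}).  Vincent Lafforgue proved the same for
hyperbolic groups (\cite{Lafforgue}).  It is not bijective in general
(\cite{HLS}), and two recent preprints give counterexamples with $A=\C$
(\cite{OpenAI1,OpenAI2}).  For $\mathrm{SL}_3(\Z)$ the question is open
(see~\cite{Valette}).

Ralf Meyer and Ryszard Nest set out in~\cite{MN} to explain what the source
of~\eqref{eq:assembly} has to do with its target.  They found a
$G$-$C^*$-algebra $\ADir$ and a class $\Dirac\in\KK^G(\ADir,\C)$, the
\emph{Dirac morphism}, such that $\mu_A$ is the induced map
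$\K_*(G\rcross(\ADir\otimes A))\to\K_*(G\rcross A)$.  They obtain $\ADir$ from
an abstract representability theorem.  Under geometric hypotheses there are
models that come from Dirac operators, for instance those of Kasparov and
Georges Skandalis in~\cite{KS}.

We show that the Dirac morphism always comes from a homomorphism of groups.  To
every countable group $G$ we attach, functorially, an extension
\[
  1\to N\to \Gt\overset{q}\to G\to 1
\]
in which \emph{$\Gt$ is a-T-menable and $N$ is torsion-free, locally nilpotent
and acyclic} (Theorem~\ref{the:cover}).  Since $N$ is amenable, $q$ induces a
surjection of reduced crossed products.  Our main result
(Theorem~\ref{the:assembly}) is that \emph{the assembly
map~\eqref{eq:assembly} is naturally isomorphic to}
\[
  q_*\colon \K_*(\Gt\rcross A)\to\K_*(G\rcross A)
\]
\emph{for all $G$ and all $A$}.  So the topological $\K$-theory of any group is
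the analytic $\K$-theory of an a-T-menable group that covers it.  The
conjecture for $G$ and $A$ says that the kernel of $\Gt\rcross A\to G\rcross A$
has vanishing $\K$-theory.  This formulation mentions neither Kasparov theory
nor proper actions.

Behind this lies a fact about groups that is of independent interest:
\emph{every countable group is the quotient of an a-T-menable group by a
locally finite normal subgroup} (Theorem~\ref{the:locally_finite}).  If $G$ is
finitely generated, the cover can be taken finitely generated and acting
properly on a CAT(0) cube complex.  Here $G$ may have property~(T), contain
expanders, or violate the Baum-Connes conjecture.  Each of these obstructions
disappears after an extension by a locally finite group.  We draw some
consequences in Section~\ref{sec:permanence}.  For instance, we get finitely
generated, non-amenable torsion groups with the Haagerup property.

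The construction is short.  We attach a variable $x_e$ to each edge of the
Cayley graph of $G$, and we declare a monomial to be zero if it contains some
variable twice.  A path is sent to the product of the elements $1\pm x_e$ along
it.  Finitely many variables generate a nilpotent algebra, and this makes the
kernel amenable.  The number of variables that occur in an element is a
conditionally negative definite function.  The main point is that these
variables form a \emph{connected} subgraph containing the base point, which
makes the function proper.

The closest earlier work that we know is the group cubization of Damian Osajda
(\cite{Osajda:cubization}).  He uses the $\Z/2$-homology cover of the Cayley
graph to extend $G$ by an Abelian group so that the extension acts without
fixed points on a CAT(0) cube complex.  This is the linear part of our
construction.  That action is not proper in general, because it does not see
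how far from the base point a loop is attached.  Walls in homology covers are
also used by Goulnara Arzhantseva, Erik Guentner and J\'an \v{S}pakula
(\cite{AGS}).  Our negative definite functions are modelled on those of Yves
Cornulier, Yves Stalder and Alain Valette for wreath products (\cite{CSV}).
The Magnus expansion without repeated letters is due to John Milnor
(\cite{Milnor}).  The notion of content, and the problem of making it
connected, appear for finite graphs in the work of Karl Auinger, Julian
Bitterlich and Martin Otto on inverse monoids (\cite{ABO}).

The theorems of Eliyahu Rips (\cite{Rips}) and of Daniel Kan and William
Thurston (\cite{KT}, see also~\cite{Leary}) also cover a given group by a
better one, in the second case with the same homology.  They do not provide
amenable kernels.  Without this there is no map between the reduced group
$C^*$-algebras, and hence no comparison with~\eqref{eq:assembly}.

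We should say what is not proved here.  We do not decide the Baum-Connes
conjecture with trivial coefficients for $\mathrm{SL}_3(\Z)$, or for any other
previously studied group for which it is open.  For such a group our theorem
turns the conjecture into a question about one explicit ideal.  We also treat
only discrete groups, whereas~\cite{MN} covers locally compact ones.

\subsection{Some general conventions}

Groups are countable and discrete, and $C^*$-algebras are separable and
complex.  We write $G\cross A$ and $G\rcross A$ for full and reduced crossed
products.  A group or a space is \emph{acyclic} if it has the integral homology
of a point.  An associative algebra is \emph{locally nilpotent} if its finitely
generated subalgebras are nilpotent.  If $I$ is such an algebra, then $1+I$ is
a locally nilpotent group.

\section{Preliminaries on a-T-menable groups and Dirac morphisms}
\label{sec:preliminaries}

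A function $\psi\colon\Gamma\to[0,\infty)$ on a group is \emph{conditionally
negative definite} if $\psi(\gamma^{-1}\gamma')=\|b(\gamma)-b(\gamma')\|^2$ for
some map $b$ from $\Gamma$ to a Hilbert space.  This property is preserved by
positive multiples, by pointwise convergent sums, and by composition with group
homomorphisms.  The characteristic function of the complement of a subgroup $H$
has it: take $b(\gamma)=\delta_{\gamma H}/\sqrt2$ in $\ell^2(\Gamma/H)$.  The
group $\Gamma$ is a-T-menable if it carries a proper conditionally negative
definite function.  Amenable groups are a-T-menable, and so is any group that
has an a-T-menable normal subgroup with amenable quotient (see~\cite{CCJJV}).

The equivariant Kasparov category $\KK^G$ is triangulated and has countable
direct sums.  Let $\gen{\CI}$ be its localising subcategory generated by the
algebras induced from finite subgroups.  A \emph{weak equivalence} is a
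morphism that becomes invertible in $\KK^F$ for each finite subgroup
$F\subseteq G$.  A \emph{Dirac morphism} is a weak equivalence $\ADir\to\C$
with $\ADir\in\gen{\CI}$.  We need the following facts.
\begin{enumerate}[(1)]
\item If $\ADir\to\C$ is a Dirac morphism, then $\mu_A$ is naturally isomorphic
  to the induced map $\K_*(G\rcross(\ADir\otimes A))\to\K_*(G\rcross A)$
  (\cite[Theorems 4.7 and 5.2]{MN}).
\item If $\Gamma$ is a-T-menable, then $\C$ belongs to the localising
  subcategory of $\KK^\Gamma$ generated by the algebras $c_0(\Gamma/L)$ for
  finite subgroups $L$ (\cite{HK} and \cite[Theorem 8.5 and Proposition
  9.2]{MN}).
\item The reduced crossed product by $\Gamma$ is a triangulated functor
  $\KK^{\Gamma\times G}\to\KK^G$ that commutes with direct sums (\cite{CE} and
  \cite[Section 10.5]{MN}).
\end{enumerate}

\section{Paths and words without repetition}
\label{sec:paths}

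Fix a generating set $S\subseteq G$, finite or not.  The Cayley graph has
vertex set $G$ and edge set $E\defeq G\times S$, where $(g,s)$ runs from $g$ to
$gs$.  Loops are allowed.  The group $G$ acts freely on $E$ by left
translation.

Let $R$ be a countable commutative ring with unit.  Let $\Mag_R$ be the free
unital $R$-algebra on variables $x_e$, $e\in E$, modulo the span of the words
in which some variable occurs twice.  The words without repetition form a
basis.  We write $\gen{u,m}$ for the coefficient of such a word $m$ in $u$.
The coefficient of the empty word is the \emph{constant term}.  The group $G$
acts on $\Mag_R$ by permuting the variables.

\begin{definition}
  The \emph{content} $C(u)\subseteq E$ of $u\in\Mag_R$ is the finite set of all
  edges $e$ such that $x_e$ occurs in a word $m$ with $\gen{u,m}\neq0$.  We
  view it as a subgraph of the Cayley graph.
\end{definition}

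A product of more than $n$ elements without constant term vanishes if only $n$
variables are involved.  So these elements form a locally nilpotent ideal, and
the elements with constant term $1$ form a countable group $\Units$.  For
$X\subseteq E$ let
\[
  \Units_X\defeq\{u\in\Units\mid C(u)\subseteq X\}.
\]
This is a subgroup.  Setting $x_e=0$ for $e\notin X$ defines a homomorphism
$\rho_X\colon\Units\to\Units_X$ that is the identity on $\Units_X$.  If $X$ is
finite, then $\Units_X$ is nilpotent.

We write a path in the Cayley graph as $w=e_1^{\eta_1}\dotsm e_n^{\eta_n}$,
where $\eta_i=\pm1$ records the direction in which $e_i$ is traversed.  We put
\[
  u(w)\defeq(1+\eta_1x_{e_1})\dotsm(1+\eta_nx_{e_n})\in\Units.
\]
Concatenation of paths corresponds to multiplication.  Reversal corresponds to
inversion because $x_e^2=0$.  Let $\Paths_R(g,h)\subseteq\Mag_R$ be the
$R$-linear span of the elements $u(w)$ for paths $w$ from $g$ to $h$.

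Let $Y\subseteq G$ be a set of vertices with characteristic function $1_Y$.
For an edge $e=(g,s)$ let $\sigma(e)\defeq1_Y(gs)-1_Y(g)$.  The edges with
$\sigma(e)\neq0$ form the \emph{boundary} of $Y$.  On any other edge, $1_Y$
takes the same value at both ends.

\begin{lemma}  \label{lem:cut}
  Let $m'm''$ be a word without repetition that involves no boundary edge
  of~$Y$.  Let $a$ be the value of $1_Y$ on the last edge of $m'$, or $1_Y(g)$
  if $m'$ is empty.  Let $b$ be the value of $1_Y$ on the first edge of $m''$,
  or $1_Y(h)$ if $m''$ is empty.  Then all $u\in\Paths_R(g,h)$ satisfy
  \[
    \sum_{\sigma(e)\neq0}\sigma(e)\,\gen{u,m'x_em''}=(b-a)\,\gen{u,m'm''}.
  \]
\end{lemma}

\begin{proof}
  By linearity we may assume $u=u(w)$ for a path $w$ as above.  Let
  $g=g_0,g_1,\dotsc,g_n=h$ be its vertices.  The coefficient of a word without
  repetition in $u(w)$ is a sum over the occurrences of this word as a
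  subsequence of $x_{e_1},\dotsc,x_{e_n}$.  Each occurrence contributes the
  product of its signs $\eta_l$.

  Fix an occurrence of $m'm''$.  Let $i$ be the position of the last letter of
  $m'$, with $i=0$ if $m'$ is empty.  Let $j$ be the position of the first
  letter of $m''$, with $j=n+1$ if $m''$ is empty.  To extend this occurrence
  to one of a word $m'x_em''$ with $\sigma(e)\neq0$, we must choose a position
  $l$ with $i<l<j$ and $\sigma(e_l)\neq0$.  So its contribution to the left
  hand side is its sign multiplied by
  \[
    \sum_{i<l<j}\eta_l\,\sigma(e_l)
    =\sum_{i<l<j}\bigl(1_Y(g_l)-1_Y(g_{l-1})\bigr)
    =1_Y(g_{j-1})-1_Y(g_i)=b-a.
  \]
  Now sum over all occurrences.
\end{proof}

\begin{proposition}  \label{pro:connected}
  Let $u\in\Paths_R(1,g)$.  Then $C(u)$ is empty, or it is connected and
  contains the vertex~$1$.  If $u\in\Units$ and $g\neq1$, then $g$ is a vertex
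  of $C(u)$ as well.
\end{proposition}

\begin{proof}
  Suppose that some component of $C(u)$ does not contain $1$, and let $Y$ be
  its set of vertices.  No boundary edge of $Y$ belongs to $C(u)$.  There is a
  word $m$ with $\gen{u,m}\neq0$ that involves an edge of this component.
  Write $m=m'm''$, where $m''$ begins with the first such edge.  Then
  Lemma~\ref{lem:cut} applies with $a=0$ and $b=1$.  Its left hand side
  vanishes, so that $\gen{u,m}=0$.  This contradiction proves the first
  assertion.

  For the second one, apply Lemma~\ref{lem:cut} to $Y=\{g\}$ and the empty
  word.  It gives $\sum\sigma(e)\gen{u,x_e}=1$.  Hence some edge at $g$ belongs
  to $C(u)$.
\end{proof}

\section{A-T-menable covers}
\label{sec:covers}

The space $\Paths_R(1,1)$ is a unital subalgebra of $\Mag_R$.  Let $I_R$ be the
ideal of its elements without constant term; it is locally nilpotent.  Define
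\[
  G_R\defeq\{(u,g)\in\Units\rtimes G\mid u\in\Paths_R(1,g)\}.
\]
This set is closed under products because
$\Paths_R(1,g)\cdot g\Paths_R(1,h)\subseteq\Paths_R(1,gh)$.  If $w$ is a path
from $1$ to $g$, then $G_R$ contains $(u(w),g)$ and its inverse.  Moreover,
$(u,g)\in G_R$ if and only if $u\cdot u(w)^{-1}\in1+I_R$.  Therefore, $G_R$ is
a subgroup, and we have an extension
\begin{equation}  \label{eq:extension}
  1\to 1+I_R\to G_R\to G\to1.
\end{equation}

\begin{theorem}  \label{the:Haagerup}
  The group $G_R$ is a-T-menable for all $G$, $S$ and $R$.
\end{theorem}

\begin{proof}
  Let $\psi$ be a $G$-invariant, conditionally negative definite function
  on~$\Units$.  Then $(u,g)\mapsto\psi(u)$ is conditionally negative definite
  on $\Units\rtimes G$, because the first component of $(u,g)^{-1}(v,h)$ is the
  translate of $u^{-1}v$ by $g^{-1}$.  We construct $\psi$ so that this
  function is proper on $G_R$.

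  Choose a map $S\to\{1,2,\dotsc\}$, $s\mapsto|s|$, with finite fibres, and let
  \[
    \psi_0(u)\defeq\sum_{(g,s)\in C(u)}|s|.
  \]
  The condition $e\in C(u)$ says that $u$ lies outside the subgroup
  $\Units_{E\setminus\{e\}}$.  Hence $\psi_0$ is conditionally negative
  definite.  It is clearly $G$-invariant.

  Write $E$ as an increasing union of finite sets $X_n$, $n\geq1$.  The
  nilpotent group $\Units_{X_n}$ carries a proper conditionally negative
  definite function $\varphi_n$.  Let
  \[
    \psi_n(u)\defeq\sum_{g\in G}\varphi_n\bigl(\rho_{X_n}(g^{-1}u)\bigr).
  \]
  The summand for $g$ vanishes unless $C(u)$ meets $gX_n$.  So the sum is
  finite, and $\psi_n$ is $G$-invariant and conditionally negative definite.
  Since $\Units$ is countable, there are $c_n>0$ such that
  $\psi\defeq\psi_0+\sum c_n\psi_n$ converges pointwise.

  Let $r>0$.  Each vertex meets only finitely many edges $(g,s)$ with
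  $|s|\leq r$.  Hence only finitely many connected subgraphs through $1$ have
  total weight at most $r$.  Choose $n$ such that $X_n$ contains all of them.
  Now let $(u,g)\in G_R$ satisfy $\psi(u)\leq r$.
  Proposition~\ref{pro:connected} shows that $u\in\Units_{X_n}$, and that $g$
  is $1$ or a vertex of $X_n$.  In addition,
  $\varphi_n(u)\leq\psi_n(u)\leq r/c_n$.  This leaves finitely many
  possibilities for $(u,g)$.
\end{proof}

\begin{theorem}  \label{the:locally_finite}
  Let $p$ be a prime.  Every countable group $G$ is the quotient of a countable
  a-T-menable group $\Gamma$ by a locally finite normal $p$-subgroup.  If $G$
  is finitely generated, then $\Gamma$ may be chosen finitely generated and
  with a metrically proper action on a CAT(0) cube complex.
\end{theorem}

\begin{proof}
  Take $R=\Z/p$.  Then $\Units_X$ is a finite $p$-group for finite $X$.  The
  first assertion follows from~\eqref{eq:extension} and
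  Theorem~\ref{the:Haagerup}.

  If $S$ is finite, let $\Gamma\subseteq G_R$ be generated by the elements
  $(1+x_{(1,s)},s)$ for $s\in S$.  It still surjects onto $G$.  For each edge
  $e$ and each left coset of $\Units_{E\setminus\{e\}}$, divide $\Units$ into
  this coset and its complement.  This defines a space with walls on which
  $\Units\rtimes G$ acts.  The number of walls between $1$ and $u$ is twice the
  number of edges in $C(u)$.  By Proposition~\ref{pro:connected} and the
  finiteness of the groups $\Units_X$, this number is a proper function on
  $G_R$.  A proper action on a space with walls yields a proper action on a
  CAT(0) cube complex (\cite{CN}).
\end{proof}

\section{Acyclic kernels}
\label{sec:acyclic}

The kernel in~\eqref{eq:extension} has homology in general, so that $G_R$ and
$G$ may have different topological $\K$-theory.  To remove this homology we let
$R$ be a polynomial ring and adjoin a group of substitutions.

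\subsection{The McLain group}

Let $U$ be the group of upper unitriangular matrices over $\Q$, with rows and
columns indexed by the ordered set $\Q$, that have only finitely many non-zero
entries off the diagonal.  It is torsion-free and locally nilpotent.  It is
also acyclic (see~\cite{Berrick}); a proof is included in the appendix.

Cut the index set at $\sqrt2$ and write the elements of $U$ as block matrices
$\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$.  Then $U$ acts on
the matrices $y=(y_{ij})_{i<\sqrt2<j}$ by $y\mapsto(ay+b)d^{-1}$.  Each entry
of the new matrix is an affine function of finitely many entries of $y$.  So
$U$ acts by automorphisms on the polynomial ring
\[
  R\defeq\Q[y_{ij}\mid i<\sqrt2<j].
\]
From now on, $R$ denotes this ring.  The normal subgroup $V\subseteq U$ defined
by $a=1$ and $d=1$ is Abelian and acts by translations of the variables.

We call a $U$-module \emph{negligible} if it is a direct summand of
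$R^{\otimes k}\otimes W$ for some $k\geq1$ and some $\Q$-vector space $W$ with
trivial action.  Tensor products of negligible modules are negligible.  So are
the exterior powers $\Lambda^k(W\otimes R)$ for $k\geq1$.

\begin{lemma}  \label{lem:negligible}
  If $M$ is negligible, then $H_*(U;M)=0$ in all degrees.
\end{lemma}

\begin{proof}
  Let $V_0\subseteq V$ be the subgroup of integral translations.  It is normal
  in $V$, and $V$ is normal in $U$.  By the Hochschild-Serre spectral sequence
  it suffices to prove $H_*(V_0;R^{\otimes k})=0$.

  The ring $R^{\otimes k}$ is a polynomial ring in $k$ copies of the variables.
  Subtract the first copy from each of the others.  The differences are
  invariant under translation, so that $R^{\otimes k}$ is a direct sum of
  copies of $R$ as a $V_0$-module.

  Enumerate the variables and write $V_0=\bigcup\Z^n$ accordingly.  As a
  $\Z^n$-module, $R$ is a direct sum of copies of $\Q[y]^{\otimes n}$.  The
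  operator $f(y)\mapsto f(y+1)-f(y)$ is surjective on $\Q[y]$, so that
  $H_*(\Z;\Q[y])$ is concentrated in degree~$1$.  By the K\"unneth Formula,
  $H_*(\Z^n;R)$ is concentrated in degree $n$.  Hence
  $H_j(V_0;R)=\varinjlim_n H_j(\Z^n;R)=0$ for each $j$.
\end{proof}

\begin{proposition}  \label{pro:acyclic}
  Let $I$ be a locally nilpotent $\Q$-algebra.  Then the group
  \[
    N(I)\defeq(1+I\otimes R)\rtimes U
  \]
  is torsion-free, locally nilpotent and acyclic.
\end{proposition}

\begin{proof}
  All three properties pass to directed unions, so we may assume that $I$ is
  nilpotent.

  A finite subset of $N(I)$ lies in a subgroup $(1+J)\rtimes U'$.  Here $U'$ is
  the unitriangular group on a finite set of indices, and $J\subseteq I\otimes
  R$ is the subalgebra generated by finitely many $U'$-orbits.  The action of
  $U'$ on $R$ is a union of finite dimensional unipotent representations.
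  Since $J$ is nilpotent, it is finite dimensional, and $U'$ acts unipotently
  on it.  Thus $(1+J)\rtimes U'$ is a unipotent group over $\Q$.  It is
  torsion-free and nilpotent.

  We prove by induction on the nilpotency degree of $I$ that $N(I)$ is acyclic
  and that $H_*(N(I);M)=0$ for all negligible $M$, where $N(I)$ acts through
  $U$.  For $I=0$ this is the acyclicity of $U$ together with
  Lemma~\ref{lem:negligible}.  Otherwise, let $W$ be the last non-zero power of
  $I$.  The subgroup $1+W\otimes R\cong W\otimes R$ is central in $1+I\otimes
  R$ and normal in $N(I)$, with quotient $N(I/W)$.  Its integral homology in
  degree $k\geq1$ is $\Lambda^k(W\otimes R)$.  So we get spectral sequences
  \[
    E^2_{jk}=H_j\bigl(N(I/W);\Lambda^k(W\otimes R)\otimes M\bigr)
    \Longrightarrow H_{j+k}(N(I);M)
  \]
  for $M$ negligible and for $M=\Z$; we read $\Lambda^0$ as $\Z$.  By the
  induction hypothesis, all terms vanish in the first case, and only
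  $E^2_{00}=\Z$ remains in the second.
\end{proof}

\subsection{The functorial cover}

We now take $S=G$ and abbreviate $I\defeq I_\Q$.  Then
$\Paths_R(g,h)=\Paths_\Q(g,h)\otimes R$ and $I_R=I\otimes R$.  The group $U$
acts on $\Mag_R$ through the coefficients.  This action commutes with that of
$G$ and preserves the spaces $\Paths_R(g,h)$.  So $U$ acts on $G_R$, and it
fixes the subgroup $G_\Q$ pointwise.

\begin{definition}
  Let $\Gt\defeq G_R\rtimes U$.  Let $q\colon\Gt\to G$ be the homomorphism that
  extends the projection $G_R\to G$ and is trivial on $U$.  Let $N\defeq\ker
  q$.
\end{definition}

\begin{theorem}  \label{the:cover}
  The group $\Gt$ is countable and a-T-menable, $q$ is surjective, and $N$ is
  torsion-free, locally nilpotent and acyclic.  The assignment $G\mapsto\Gt$ is
  a functor and $q$ is a natural transformation.
\end{theorem}

\begin{proof}
  The normal subgroup $G_R$ is a-T-menable by Theorem~\ref{the:Haagerup}, and
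  the quotient $U$ is amenable.  Hence $\Gt$ is a-T-menable.  We have $N=N(I)$,
  so that Proposition~\ref{pro:acyclic} applies.  A homomorphism $G\to H$ maps
  edges to edges and paths to paths.  The resulting substitution of variables
  maps words with a repetition to words with a repetition.  So it induces a
  $U$-equivariant homomorphism $G_R\to H_R$.
\end{proof}

We also need to control the finite subgroups of $\Gt$.

\begin{lemma}  \label{lem:finite}
  Each finite subgroup $F\subseteq G$ has a lifting $s\colon F\to\Gt$.  Any two
  liftings are conjugate by an element of $N$.  The centraliser of $s(F)$ in
  $N$ is acyclic.
\end{lemma}

\begin{proof}
  Let $X\defeq F\times F\subseteq E$ be the set of edges between elements of
  $F$.  The elements $(u,f)\in G_\Q$ with $f\in F$ and $C(u)\subseteq X$ form
  an extension of $F$ by $1+I_0$, where $I_0\subseteq I$ is a nilpotent
  subalgebra.  The normal subgroups $1+I_0^k$ have $\Q$-vector spaces as
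  successive quotients.  The group $H^2(F;{-})$ vanishes on such modules, so
  the extension splits.  This gives a lifting $s\colon F\to G_\Q$.

  Let $s'$ be another lifting.  It takes values in $G_R$ because $\Gt/G_R=U$ is
  torsion-free.  The elements $s'(f)s(f)^{-1}$ lie in the affine space $1+I_R$.
  So does their average
  \[
    c\defeq\frac1{|F|}\sum_{f\in F}s'(f)s(f)^{-1}.
  \]
  Computing in the skew group ring $\Mag_R\rtimes G$, we get
  $s'(f)\,c\,s(f)^{-1}=c$ for all $f\in F$.  Thus $c\in N$ conjugates $s$ to
  $s'$.

  The group $s(F)\subseteq G_\Q$ commutes with $U$.  It acts on $I\otimes R$ by
  conjugation through algebra automorphisms of $I$.  Hence its centraliser in
  $N$ is $N(I^F)$, where $I^F$ is the fixed point algebra.  This group is
  acyclic by Proposition~\ref{pro:acyclic}.
\end{proof}

\section{The Dirac morphism and the assembly map}
\label{sec:Dirac}

For a subgroup $F\subseteq G$ we write $\Ft\defeq q^{-1}(F)$.

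\begin{lemma}  \label{lem:finite_K}
  If $F$ is finite, then $q_*\colon\K_*(C^*(\Ft))\to\K_*(C^*(F))$ is an
  isomorphism.
\end{lemma}

\begin{proof}
  Let $Z$ be a universal proper $\Ft$-CW-complex.  The torsion-free group $N$
  acts freely on it, and $N\backslash Z$ is an $F$-CW-complex.  The assembly
  map for full group $C^*$-algebras is natural for group homomorphisms
  (\cite{MV}).  It is bijective for the amenable groups $\Ft$ and $F$
  (\cite{HK}).  Thus it identifies $q_*$ with the map
  \[
    \K_*^{\Ft}(Z)\cong\K_*^F(N\backslash Z)\to\K_*^F(\mathrm{point})
  \]
  in equivariant $\K$-homology with compact supports.

  Let $L\subseteq F$ be a subgroup and let $s$ be a lifting of $L$.  The
  stabiliser of any $z\in Z$ injects into $F$.  So $Nz$ is fixed by $L$ if and
  only if $z$ is fixed by some lifting of $L$.  By Lemma~\ref{lem:finite},
  $(N\backslash Z)^L$ is therefore the image of $Z^{s(L)}$.  Suppose that $z$
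  and $nz$ both lie in $Z^{s(L)}$, with $n\in N$.  Then $s(l)$ and
  $n^{-1}s(l)n$ fix $z$ and have the same image in $F$, so they are equal for
  all $l\in L$.  Hence $(N\backslash Z)^L$ is the quotient of the contractible
  space $Z^{s(L)}$ by the free action of the centraliser of $s(L)$ in $N$.  It
  is acyclic by Lemma~\ref{lem:finite}.

  Consequently, the cellular chain complexes of the fixed point sets form a
  free resolution of the constant functor $\Z$ on the orbit category of $F$.
  This functor is itself free, being represented by $F/F$.  So $N\backslash Z$
  has the Bredon homology of a point for all coefficient systems.  The
  equivariant Atiyah-Hirzebruch spectral sequence (see~\cite{MV}) finishes the
  proof.
\end{proof}

Let $\Gt$ act on the set $G$ by left translation through $q$, and let $G$ act
on it by right translation.  These actions commute.  Thus
\[
  \ADir\defeq\Gt\rcross c_0(G)
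\]
is a $G$-$C^*$-algebra.  It agrees with the full crossed product because the
stabiliser $N$ is amenable.  Hence $q$ induces an equivariant surjection
\[
  \varepsilon\colon\ADir\to G\cross c_0(G)=\Comp(\ell^2G),
\]
where $G$ acts on $\ell^2G$ by the right regular representation.  Composing
with the Morita equivalence between $\Comp(\ell^2G)$ and $\C$, we get
$\Dirac\in\KK^G(\ADir,\C)$.

The following observation will be used twice.  Let $F\subseteq G$ be any
subgroup and let $A$ be a $G$-$C^*$-algebra.  Then
\[
  F\rcross(\ADir\otimes A)=(F\times\Gt)\rcross(c_0(G)\otimes A).
\]
The group $F\times\Gt$ acts transitively on $G$.  The stabiliser of $1$
consists of the pairs $(q(\gamma),\gamma)$ with $\gamma\in\Ft$.  So the
projection $\delta_1\in c_0(G)$ cuts out a full corner isomorphic to
$\Ft\rcross A$.  In the same way, it cuts out a full corner $F\rcross A$ in
$F\rcross(\Comp(\ell^2G)\otimes A)$, and $\varepsilon$ restricts to the
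quotient map between these corners.  Thus we have a natural commutative diagram
\begin{equation}  \label{eq:corner}
  \begin{array}{ccc}
    \K_*(\Ft\rcross A)&\overset{q_*}\longrightarrow&\K_*(F\rcross A)\\[2pt]
    {\scriptstyle\cong}\big\downarrow&&\big\Vert\\[2pt]
    \K_*\bigl(F\rcross(\ADir\otimes A)\bigr)&
    \overset{\Dirac_*}\longrightarrow&\K_*(F\rcross A).
  \end{array}
\end{equation}

\begin{theorem}  \label{the:Dirac}
  The class $\Dirac$ is a Dirac morphism for $G$.
\end{theorem}

\begin{proof}
  For a $\Gt$-$C^*$-algebra $B$ let $\Phi(B)\defeq\Gt\rcross(c_0(G)\otimes B)$,
  with $G$ acting on $c_0(G)$ as above.  By fact~(3) of
  Section~\ref{sec:preliminaries}, this is a triangulated functor
  $\KK^{\Gt}\to\KK^G$ that commutes with direct sums.  We have
  $\Phi(\C)=\ADir$.

  Let $L\subseteq\Gt$ be finite.  Since $L\cap N$ is trivial, $\Gt$ acts freely
  on $G\times\Gt/L$.  The orbit space is isomorphic to $G/q(L)$ as a $G$-set.
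  So $\Phi(c_0(\Gt/L))$ is equivariantly Morita equivalent to $c_0(G/q(L))$.
  As $\Gt$ is a-T-menable, fact~(2) shows that $\ADir$ belongs to the
  localising subcategory generated by the algebras $c_0(G/L')$ for finite
  subgroups $L'\subseteq G$.  In particular, $\ADir\in\gen{\CI}$.

  Let $F\subseteq G$ be finite.  It follows that the restrictions of $\ADir$
  and $\C$ to $F$ both lie in the localising subcategory of $\KK^F$ generated
  by the algebras $C(F/L)$ for $L\subseteq F$.  So does the mapping cone $B$ of
  the restriction of $\Dirac$.  Frobenius reciprocity and the Green-Julg
  Theorem give
  \[
    \KK^F_*(C(F/L),B)\cong\K_*(L\cross B).
  \]
  These groups vanish by~\eqref{eq:corner} and Lemma~\ref{lem:finite_K},
  applied to $L$.  The objects $B'$ with $\KK^F_*(B',B)=0$ form a localising
  subcategory, which therefore contains $B$.  Hence $B\cong0$, and $\Dirac$ is
  a weak equivalence.
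\end{proof}

\begin{theorem}  \label{the:assembly}
  Let $G$ be a countable group and let $A$ be a $G$-$C^*$-algebra.  There is a
  natural isomorphism $\Ktop_*(G,A)\cong\K_*(\Gt\rcross A)$ that identifies the
  Baum-Connes assembly map $\mu_A$ with
  \[
    q_*\colon\K_*(\Gt\rcross A)\to\K_*(G\rcross A).
  \]
  Thus $G$ satisfies the Baum-Connes conjecture with coefficients $A$ if and
  only if the kernel of the surjection $\Gt\rcross A\to G\rcross A$ has
  vanishing $\K$-theory.
\end{theorem}

\begin{proof}
  Combine Theorem~\ref{the:Dirac}, fact~(1) of
  Section~\ref{sec:preliminaries}, and the diagram~\eqref{eq:corner} for $F=G$.
  The last assertion follows from the six term exact sequence.
\end{proof}

The vertical isomorphism in~\eqref{eq:corner} comes from a full corner, so it
is a $\KK$-equivalence.  Hence $\Gt\rcross A$ is a model for the derived
crossed product of~\cite{MN}.  The assembly map for any other functor on $\KK$,
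such as $\K$-homology or local cyclic homology, is likewise obtained by
applying that functor to $\Gt\rcross A\to G\rcross A$.

\section{Permanence properties}
\label{sec:permanence}

The Baum-Connes conjecture with coefficients passes to subgroups and to
directed unions, and it behaves well for extensions (see \cite[Section
10]{MN}).  For quotients by locally finite normal subgroups we get the
opposite.

\begin{corollary}  \label{cor:quotients}
  None of the following properties of finitely generated groups passes to
  quotients by locally finite normal subgroups: the Haagerup property,
  $\K$-amenability, coarse embeddability into Hilbert space, and the
  Baum-Connes conjecture with coefficients.
\end{corollary}

\begin{proof}
  The group $\Gamma$ in Theorem~\ref{the:locally_finite} has all these
  properties (\cite{HK}).  An infinite group with property~(T) violates the
  first two.  A group containing an isometrically embedded expander violates
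  the last two (\cite{HLS,Osajda:labellings}).
\end{proof}

The counterexamples in \cite{OpenAI1,OpenAI2} give the same conclusion for the
conjecture with trivial coefficients.  For exact groups, this permanence
question turns out to be the whole conjecture.

\begin{corollary}  \label{cor:exact}
  Every exact group is the quotient, by a locally finite normal subgroup, of an
  exact group that satisfies the Baum-Connes conjecture with coefficients.
  Hence this conjecture holds for all exact groups if and only if, among exact
  groups, it passes to such quotients.
\end{corollary}

\begin{proof}
  Use Theorem~\ref{the:locally_finite}, \cite{HK}, and the fact that exactness
  is preserved by extensions (see~\cite{BO}).
\end{proof}

Finally, many properties of $G$ are inherited by any extension with amenable
kernel.  All of them can therefore occur among a-T-menable groups.

\begin{corollary}  \label{cor:examples}
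  There are finitely generated, non-amenable torsion groups that act properly
  on CAT(0) cube complexes.  Every countable group $G$ has an a-T-menable cover
  $q\colon\Gt\to G$ that induces isomorphisms both in integral homology and in
  real bounded cohomology.
\end{corollary}

\begin{proof}
  Apply Theorem~\ref{the:locally_finite} to a non-amenable free Burnside group
  (\cite{Adian}).  The second assertion holds because $N$ is acyclic and
  amenable (see~\cite{Gromov} for bounded cohomology).
\end{proof}

Similarly, the cover of a non-exact group is not exact, because quotients of
exact $C^*$-algebras are exact (see~\cite{BO}).  Thus any non-exact group
yields a non-exact a-T-menable group.  Such groups were first obtained through
small cancellation theory (see~\cite{Osajda:labellings}).

\appendix

\section{The McLain group is acyclic}

The group $U$ is the directed union of the unitriangular groups $U_T$ over $\Q$
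on the finite subsets $T\subseteq\Q$.  For $k\geq1$, the group $H_k(U_T;\Z)$ is
a $\Q$-vector space (\cite{HMR}).  It is naturally isomorphic to the homology
$H_k(\mathfrak{u}_T)$ of the Lie algebra of $U_T$ (\cite{Pickel}).

By Kostant's Theorem (\cite{Kostant}), any weight $\lambda$ of the diagonal
torus in $H_k(\mathfrak{u}_T)$ is a sum of $k$ positive roots and satisfies
$(\lambda,\lambda)=2(\lambda,\rho)$.  Here $\rho$ is half the sum of the
positive roots, and the inner product is normalised so that $(\alpha,\rho)$ is
the height of a root $\alpha$.

Enlarge $T$ to $T'$ by inserting one new index between any two consecutive
ones.  This leaves $(\lambda,\lambda)$ unchanged and doubles the positive
number $(\lambda,\rho)$.  So $\lambda$ does not occur in
$H_k(\mathfrak{u}_{T'})$.  The map $H_k(\mathfrak{u}_T)\to
H_k(\mathfrak{u}_{T'})$ preserves weights and therefore vanishes.  Passing to
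the limit, we get $H_k(U;\Z)=0$ for all $k\geq1$.

\end{document}
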